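\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\BB}{\mathbb B}
\newcommand{\ZZ}{\mathcal Z}\newcommand{\B}{\mathcal B}\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\HH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fs}{\mathfrak s}\newcommand{\rv}{\mathrm v}
\newcommand{\GP}{\mathrm{GP}}\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Sht}{\mathrm{Sht}}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ad}{Ad}

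\title{Stability of positive depth projectors in the Bernstein center\\
for all residue characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a tamely ramified connected reductive group over a non-archimedean local
field $k$. For each rational $r>0$ we attach idempotents in the depth-$r$ Bernstein center
to geometric classes of Moy--Prasad types. We show that the Hecke operators of Fargues and
Scholze preserve the resulting decomposition of the category of smooth representations;
in particular, they preserve depth. When $k$ has characteristic zero, we deduce that these
idempotents are very stable, with no condition on the residue characteristic or on $r$.
This proves a strong form of a conjecture of Bhattacharya and Chen in all positive depths.
We also extend their limit description of the depth-$r$ center to all reductive groups.
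\end{abstract}
\tableofcontents

\section{Introduction}

Let $k$ be a non-archimedean local field with uniformizer $\varpi$ and residue field
$\F_q$ of characteristic $p$, and let $G$ be a connected reductive group over $k$. Write
$R(G)$ for the category of smooth complex representations of $G(k)$ and $\ZZ(G)$ for its
center. For $r\in\Q_{\ge0}$, the representations of depth at most $r$ form a direct factor
$R(G)_{\le r}$, whose center is denoted by $\ZZ^r(G)$. A function $f\in C_c^\infty(G(k))$
is \emph{unstable} if its strongly regular stable orbital integrals vanish. An element
$z\in\ZZ(G)$ is \emph{stable} if its distribution kills unstable functions, and
\emph{very stable} if $z*f$ is unstable whenever $f$ is. In characteristic zero, very
stable elements are stable \cite{Var}.

For split $G$ and $p>2$, Bhattacharya and Chen \cite{BC} describe $\ZZ^r(G)$ as a limit
of Hecke algebras. For $r\in\Z_{(p)}$ they map the functions on depth-$r$ Deligne--Lusztig
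parameters to $\ZZ^r(G)$, and when $p\nmid|W|$ they use this to decompose $R(G)$. They
conjecture that for large $p$ the elements so obtained are stable. We remove the
restrictions on $p$ and $r$ from the positive depth constructions, and prove that the
resulting elements are very stable.

\subsection{The depth-$r$ center}

Let $r\in\frac1m\Z_{\ge0}$, and let $[\B_m]$ be the set of refined facets of the reduced
building $\B(G,k)$, as in \cite{BKV}. Write $\sigma\preceq\tau$ if $\sigma$ is a face of
$\tau$, and let $\delta_\sigma$ be the idempotent of $G_{\sigma,r+}$. Let $A^r(G)$ be the
algebra of families $(h_\sigma)_{\sigma\in[\B_m]}$ of compactly supported
$G_{\sigma,r+}$-bi-invariant functions such that
\[
h_{g\sigma}=\Ad(g)h_\sigma\quad(g\in G(k)),\qquad
h_\tau=h_\sigma*\delta_\tau\quad(\sigma\preceq\tau).
\]
For split $G$, restriction to a closed chamber identifies $A^r(G)$ with the limit in
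\cite[Theorem 1.1]{BC}; see \cite[\S3.1]{BC}.

\begin{theorem}\label{thm:center}
For every connected reductive $G$ and every $r\in\Q_{\ge0}$, the map
$z\mapsto(z*\delta_\sigma)_\sigma$ is an algebra isomorphism $\ZZ^r(G)\to A^r(G)$.
\end{theorem}

\subsection{Geometric parameters}

Suppose now that $G$ is \emph{tame}, that is, split over a tamely ramified extension.
A type of depth $r>0$ is a pair $(x,Y)$ with $x\in\B(G,k)$ and $Y\in\fg^*(k)_{x,-r}$. It
defines a character $\chi_{x,Y}$ of $G_{x,r}$. In Definition \ref{def:GP} we divide types
into finitely many \emph{geometric classes} $[Y]$, by association over a tame extension of
$\breve k$. Let $\GP_r(G)$ be the set of these classes.

\begin{theorem}\label{thm:xi}
Let $G$ be tame and $r\in\Q_{>0}$. There is an injective algebra homomorphism
\[
\xi^r:\C[\GP_r(G)]\longrightarrow\ZZ^r(G)
\]
from the algebra of functions on $\GP_r(G)$, such that $\xi^r(\lambda)$ acts by
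$\lambda([Y])$ on every irreducible representation containing $\chi_{x,Y}$. The element
$\xi^r(1_{[0]})$ is the projector to depth $<r$. If $G$ is split, $p>2$ and
$r\in\Z_{(p)}$, the image of $\xi^r$ contains the image of the map of
\cite[Theorem 1.2]{BC}.
\end{theorem}

For a nonzero class $\vartheta\in\GP_r(G)$ put $e_\vartheta=\xi^r(1_\vartheta)$, and let
$e_0$ be the depth-zero projector. Each irreducible representation is fixed by exactly one
of these idempotents. Bernstein's decomposition therefore gives
\begin{equation}\label{eq:dec}
R(G)=\prod_\vartheta R(G)_\vartheta,\qquad
\vartheta\in\{0\}\sqcup\coprod_{r\in\Q_{>0}}\bigl(\GP_r(G)\setminus\{[0]\}\bigr),
\end{equation}
for every $p$.

\subsection{Hecke operators and stability}

Fix $\ell\ne p$ and an isomorphism $\C\cong\bar\Q_\ell$. For a basic element
$b\in G(\breve k)$, let $i_b$ be the inclusion of the corresponding open stratum of
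$\Bun_G$. For a representation $V$ of the dual group, let $T_V$ be the Hecke operator of
\cite{FS}. Since $G$ and $G_b$ agree over $\breve k$, their geometric classes can be
compared. We put $R(G_b)_\vartheta=0$ if $\vartheta$ contains no type of $G_b$.

\begin{theorem}\label{thm:hecke}
Let $G$ be tame and $b$ basic. If $\pi\in R(G)_\vartheta$, then every cohomology group of
$i_b^*T_Vi_{1!}\pi$ lies in $R(G_b)_\vartheta$. In particular, $i_b^*T_Vi_{1!}$ preserves
depth.
\end{theorem}

Our main result is the following consequence.

\begin{theorem}\label{thm:stable}
Let $k$ have characteristic zero and let $G$ be tame. Then every $e_\vartheta$ is very
stable. Hence the image of $\xi^r$ is very stable for every $r\in\Q_{>0}$, and so is the
projector to $R(G)_{\le r}$ for every $r\in\Q_{\ge0}$.
\end{theorem}

The closest earlier result is due to Bhattacharya and Li \cite{BL}. They prove the
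stability asserted in \cite[Conjecture 1.1]{BC} in positive depth, for split groups in
characteristic zero, assuming $p\nmid|W|$ and the existence of a suitable quasi-logarithm.
They also treat strongly regular parameters of depth zero for large $p$. Their positive
depth method goes back to Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}, who prove that
the depth-$r$ projector is stable if $r=0$ or if $p$ is very good (good suffices in
characteristic zero). Theorem \ref{thm:stable} allows all primes, including the bad ones,
all denominators of $r$, and non-split groups, and it gives very stability.

The Deligne--Lusztig parameters of positive depth are those of \cite{BC,CDT}. Projectors
built from associate classes of types appear in \cite{MSa}, and finer decompositions are
obtained under restrictions on $p$ by Dat and Fintzen \cite{DF}. Cotner and Feng
\cite{CF} compute the inertial Fargues--Scholze parameters of Yu's representations. We do
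not use Yu's construction, which is not exhaustive for small $p$.

To prove Theorem \ref{thm:hecke}, we cut the Fargues--Fontaine curve along a circle that
avoids the leg, and reglue bundles by Moy--Prasad subgroups over the ring of functions of
that circle. This turns each $\chi_{x,Y}$ into an Artin--Schreier sheaf. If two types lie
in different classes, every modification admits a one-parameter family of regluings along
which these sheaves differ, and this forces the homology to vanish. The models for this
argument are the disjointness theorem of Deligne and Lusztig \cite[Theorem 6.2]{DL} and
the intertwining argument of Moy and Prasad \cite{MP94}. The passage from Hecke operators
to stability follows the strategy of Fu \cite{Fu1} and Hansen \cite{Han}, who apply the
character formula of \cite{HKW} to excursion operators.

\subsection{Organization and conventions}

Section \ref{sec:back} collects background. Theorems \ref{thm:center} and \ref{thm:xi} are
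proved in Sections \ref{sec:center} and \ref{sec:xi}. Section \ref{sec:fields} studies
types over valued fields, Section \ref{sec:hecke} proves Theorem \ref{thm:hecke}, and
Section \ref{sec:stable} proves Theorem \ref{thm:stable}. Section \ref{sec:comments}
states what is left open; in particular, we do not prove the depth-zero case of the
conjecture unconditionally.

Outside Section \ref{sec:center}, $G$ is tame. Valuations are additive, with
$\rv(\varpi)=1$. We put $\F=\bar\F_q$ and $\Lambda=\bar\Q_\ell$, and fix a nontrivial
character $\psi$ of $\F_q$.

\section{Background and notation}\label{sec:back}

\subsection{Moy--Prasad subgroups over Banach algebras}

Fix a field $L=\breve k(\varpi^{1/e})$, with $p\nmid e$, over which $G$ splits. It also
splits the Levi subgroups and inner forms of $G$. Put $\Gamma=\Gal(L/\breve k)$, and
extend Frobenius to $L$ by fixing $\varpi^{1/e}$.

Choose a split maximal torus $T\subset G_L$, a Chevalley model, and a closed embedding of
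that model in a general linear group over $\Z$. Let $\mathfrak e$ be the algebra of
matrices commuting with the center of $G$. It contains $G$ and $\fg$, and its weights lie
in the root lattice. Let $(X_i)$ be a basis of the integral Lie algebra consisting of
negative root vectors, a basis of $X_*(T)$, and positive root vectors, in this order. Let
$\alpha_i$ be the weight of $X_i$. Define $\eta_i(t)$ to be $u_{\alpha_i}(t)$ for a root
vector, and $\lambda(1+t)$ if $X_i$ comes from the cocharacter $\lambda$. Then
\[
\eta_i(t)=1+\sum_{j\ge1}D_{ij}t^j,\qquad D_{i1}=X_i,
\]
where $D_{ij}$ is an integral matrix of weight $j\alpha_i$.

Identify the apartment of $T$ with $X_*(T_{\rm ad})\otimes\R$. Let $D$ be a commutative
$L$-algebra with a submultiplicative valuation $w$ extending $\rv$. For $x$ in the
apartment, define $\rv_x$ on $\fg(D)$, $\fg^*(D)$ and $\mathfrak e(D)$ by
\[
\rv_x\Bigl(\sum c_\beta E_\beta\Bigr)=\min\bigl(w(c_\beta)+\beta(x)\bigr),
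\]
where the $E_\beta$ form an integral basis and $E_\beta$ has weight $\beta$. We write
$\fg(D)_{x,s}$ for $\{\rv_x\ge s\}$. If $D$ is complete and $s>0$, put
$G(D)_{x,s}=\{g\in G(D):\rv_x(g-1)\ge s\}$.

\begin{lemma}\label{lem:coord}
The elements of $G(D)_{x,s}$ are exactly the products $g=\prod_i\eta_i(c_i)$ with
$w(c_i)+\alpha_i(x)\ge s$, and the $c_i$ are unique. The element $\log g=\sum c_iX_i$
satisfies $\rv_x(g-1-\log g)\ge2s$, and $\log$ induces a group isomorphism
\[
G(D)_{x,s}/G(D)_{x,2s}\cong\fg(D)_{x,s}/\fg(D)_{x,2s}.
\]
\end{lemma}
\begin{proof}
For $x=0$ this is the description of a congruence subgroup by the big cell, since the ideal
$\{w\ge s\}$ lies in the Jacobson radical of $\{w\ge0\}$. After completed extension of
scalars to a field with value group $\R$, every $x$ is a $T$-translate of $0$.
\end{proof}

The coordinates show that these groups, and this isomorphism, do not depend on the
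embedding. The parahoric $G(L)_{x,0}$ preserves $\rv_x$ and acts transitively on the
apartments containing $x$. So they are canonically defined for every $x\in\B(G,L)$, and are
compatible with $\Gamma$ and Frobenius.

\begin{lemma}\label{lem:avg}
Let $\Gamma$ act on a group $I$ that is complete for a filtration $I=I_1\supset
I_2\supset\cdots$ by $\Gamma$-stable normal subgroups. Suppose each $I_j/I_{j+1}$ is abelian
and killed by a power of $p$. Then $I^\Gamma\to(I/I_2)^\Gamma$ is surjective.
\end{lemma}
\begin{proof}
Since $p\nmid|\Gamma|$, we have $H^1(\Gamma,I_j/I_{j+1})=0$. So an invariant class modulo
$I_j$ lifts to an invariant class modulo $I_{j+1}$. Pass to the limit.
\end{proof}

If $D$ is a Banach $\breve k$-algebra and $x\in\B(G,\breve k)$, we write
$D_L=D\otimes_{\breve k}L$ and put $G(D)_{x,s}=G(D_L)_{x,s}^\Gamma$. By Lemma
\ref{lem:avg}, the isomorphism of Lemma \ref{lem:coord} also holds over $D$. We use the
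standard facts of tame descent: $\B(G,k)$ is the fixed locus of $\Gamma$ and Frobenius in
$\B(G,L)$; for $x\in\B(G,k)$ we have $G(k)\cap G(L)_{x,s}=G_{x,s}$; and $\rv_x$ is then
diagonal in some $k$-basis of $\fg$.

\subsection{Period rings}

Let $C$ be the tilt of the completed algebraic closure of $k$, and choose $a\in C$ with
$a^\sharp=\varpi$. For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $C$, let $\rv_R$ be
the spectral valuation, normalized by $\rv_R(a)=1$. On the ring of ramified Witt series
$\sum_{n\gg-\infty}[c_n]\varpi^n$ with bounded coefficients $c_n\in R$, put
\[
w_\rho\Bigl(\sum[c_n]\varpi^n\Bigr)=\inf_n\bigl(n+\rho\,\rv_R(c_n)\bigr),\qquad
\text{so that}\quad w_\rho\circ\varphi=w_{q\rho}.
\]
Fix a rational number $\rho_0$ with $\rho_0<1<q\rho_0$. Let $A_R$ be the completion of this
ring for $\min(w_{\rho_0},w_{q\rho_0})$, and $B_R$ its completion for $w_{\rho_0}$. We denote
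both valuations by $w$. There are two maps $A_R\to B_R$ that do not decrease $w$, namely
Frobenius $\varphi$ and restriction; we omit the latter from the notation. The element
$\zeta=\varpi-[a]$ defines a degree one divisor, the \emph{leg}. Both $\zeta$ and
$\varphi(\zeta)$ are units of $B_R$.

We use the following facts; see \cite[Chapters 1--2]{FF}, \cite[\S5]{KL} and
\cite[II.1--II.2]{FS}.
\begin{itemize}
\item[(P1)] $A$ and $B$ are v-sheaves. They are the rings of functions on an annulus and on
one of its boundary circles. The Fargues--Fontaine curve is obtained by gluing the two ends
of the annulus along $\varphi$, and $A_R^{\varphi=1}=C^0(|S|,k)$.
\item[(P2)] If $R$ is a field, then for $\rho\in[\rho_0,q\rho_0]$ the valuation $w_\rho$ on
$(A_R)_L$ is multiplicative. For $f\ne0$, the value $w_\rho(f)$ is finite and continuous in
$\rho$.
\end{itemize}

\subsection{Hecke operators}

We work with solid $\Lambda$-sheaves on small v-stacks over $\Spa C$. For any map $f$, the
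functor $f^*$ has a left adjoint $f_\natural$, which satisfies base change and the
projection formula \cite[Proposition VII.3.1]{FS}. The category $D_{\rm lis}$ of a basic
stratum is the derived category of smooth representations of $G_b(k)$
\cite[Proposition VII.7.1]{FS}. With the leg fixed at $\zeta$, we have
\[
T_V(\mathcal A)=p_{2\natural}(p_1^*\mathcal A\otimes\mathcal S_V),
\]
where $p_1,p_2$ are the projections from the Hecke stack to $\Bun_G$, and $\mathcal S_V$ is
a solid complex pulled back from the local Hecke stack. The functor $T_V$ preserves
$D_{\rm lis}$, commutes with colimits, and has $T_{V^*}$ as left and right adjoint
\cite[IX.2]{FS}.

Let $\BB=\Spa C\langle t^{1/p^\infty}\rangle$. Let $\LL_{\rm AS}$ be the local system on
$\BB$ attached to $\psi$ and the cover $y-y^q=t$.

\begin{lemma}\label{lem:solid}
\emph{(a)} If $g$ is a torsor under a pro-$p$ group, then $g_\natural g^*\mathcal
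F\to\mathcal F$ has a section.

\emph{(b)} For $f:\BB\to\Spa C$ we have $f_\natural\Lambda=\Lambda$ and
$f_\natural\LL_{\rm AS}=0$.
\end{lemma}
\begin{proof}
(a) By the projection formula it suffices to treat $\mathcal F=\Z_\ell$. The sheaf
$g_\natural\Z_\ell$ is the limit of the pushforwards from the finite levels, and normalized
Haar measure gives the section.

(b) The first claim amounts to $R\Gamma(\BB,N)=N$ for all solid $\Z_\ell$-sheaves $N$ on
$\Spa C$. This holds for finite $N$. Every solid sheaf is a filtered colimit of cofiltered
limits of finite ones \cite[Theorem VII.1.3]{FS}. Both sides commute with these operations,
because $\BB$ is quasicompact and quasiseparated. The total space of the Artin--Schreier
cover is again $\BB$. Its homology is thus $\Lambda$ with trivial action of $\F_q$, and the
$\psi$-part is zero.
\end{proof}

\section{The depth-$r$ center of an arbitrary reductive group}\label{sec:center}

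We use that $R(G)_{\le r}$ consists of the representations $\pi$ spanned by the subspaces
$\delta_\sigma\pi$, and that it is closed under subobjects \cite{MP94,BKV}. The following
argument is in the spirit of the consistent systems of idempotents of \cite{MSo}.

\begin{lemma}\label{lem:path}
For $h\in A^r(G)$ and any $\sigma,\tau\in[\B_m]$, we have
$\delta_\tau*h_\sigma=h_\tau*\delta_\sigma$.
\end{lemma}
\begin{proof}
If $\sigma\preceq\tau$, then $G_{\sigma,r+}\subset G_{\tau,r+}$, and $G_{\tau,r+}$ fixes
$\sigma$. So $h_\sigma$ commutes with $\delta_\tau$, and both sides equal $h_\tau$. The
case $\tau\preceq\sigma$ is similar.

In general, join $x\in\sigma$ to $y\in\tau$ by a segment in an apartment, and induct on the
number of refined facets that it meets. Let $\sigma_1$ be the one following $\sigma$; the
two are comparable. Apply the Iwahori factorization to $G_{\sigma_1,r+}$, using a minimal
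parabolic for which $y-x$ is dominant. One unipotent factor lies in $G_{\tau,r+}$, the other
lies in $G_{\sigma,r+}$, and the Levi factor lies in both. Hence
$\delta_\tau*\delta_{\sigma_1}*\delta_\sigma=\delta_\tau*\delta_\sigma$, and
\[
\delta_\tau*h_\sigma=\delta_\tau*\delta_{\sigma_1}*h_\sigma
=\delta_\tau*h_{\sigma_1}*\delta_\sigma
=h_\tau*\delta_{\sigma_1}*\delta_\sigma=h_\tau*\delta_\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
The map is an algebra homomorphism, and it is injective because the $\delta_\sigma\pi$ span
each $\pi\in R(G)_{\le r}$. Given $h\in A^r(G)$, define $z$ on $\pi$ by
$z(\sum v_i)=\sum h_{\sigma_i}v_i$, for $v_i\in\delta_{\sigma_i}\pi$. If $\sum v_i=0$, Lemma
\ref{lem:path} gives
\[
\delta_\tau\sum h_{\sigma_i}v_i=h_\tau\sum v_i=0\qquad\text{for all }\tau.
\]
The vectors killed by all $\delta_\tau$ form a subrepresentation, which must be zero. So $z$
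is well defined. It is $G(k)$-equivariant and functorial in $\pi$, and
$z*\delta_\sigma=h_\sigma$.
\end{proof}

\section{From geometric parameters to the center}\label{sec:xi}

Fix $r\in\Q_{>0}$. The character of a type $(x,Y)$ is
$\chi_{x,Y}(g)=\psi(\langle Y,\log g\rangle\bmod\varpi)$. Every character of
$G_{x,r}/G_{x,r+}$ has this form. Moving $x$ within its refined facet, we may always assume
that its coordinates are rational.

\begin{definition}\label{def:GP}
Let $\sim$ be the equivalence relation on $\bigcup_{x\in\B(G,L)}\fg^*(L)_{x,-r}$ generated by
\begin{itemize}
\item[(E1)] $Y\sim gY$ for $g\in G(L)$;
\item[(E2)] $Y\sim Y'$ if $\rv_x(Y)\ge-r$ and $\rv_x(Y-Y')>-r$ for some $x\in\B(G,L)$.
\end{itemize}
Let $\GP_r(G)$ be the set of classes $[Y]$ of types $(x,Y)$ over $k$.
\end{definition}

This set is finite, since $G(k)$ has finitely many orbits on refined facets.

\begin{lemma}\label{lem:zero}
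If a type $(x,Y)$ has $Y\sim0$, then there are points $y\in\B(G,k)$ arbitrarily close to $x$
with $\rv_y(Y)>-r$.
\end{lemma}
\begin{proof}
The function $y\mapsto\rv_y(Y)$ is continuous and concave along geodesics. Consider the set
of $Z\in\fg^*(L)$ with $\rv_y(Z)>-r$ for some $y\in\B(G,L)$. It is stable under (E1). It is
also stable under (E2): if $\rv_{x_1}(Z)\ge-r$ and $\rv_{x_1}(Z-Z')>-r$, then both $Z$ and
$Z-Z'$ have valuation $>-r$ at the points of $(x_1,y]$ near $x_1$. So this set contains $Y$.

Choose $c>-r$ such that the closed convex set $\{y:\rv_y(Y)\ge c\}$ is nonempty. Its point
nearest to $x$ is fixed by $\Gamma$ and Frobenius, and hence lies in $\B(G,k)$. Move from
this point towards $x$ and use concavity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:xi}]
For $x\in\sigma$, let $e_{x,Y}$ be the idempotent of $\chi_{x,Y}$, and put
\[
h_\sigma=\sum_{Y\in\fg^*(k)_{x,-r}/\fg^*(k)_{x,-r+}}\lambda([Y])\,e_{x,Y}.
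\]
This family is $G(k)$-equivariant. If $\sigma\preceq\tau$ and $y\in\tau$, then
\[
G_{x,r+}\subset G_{y,r+}\subset G_{y,r}\subset G_{x,r}.
\]
In any representation, the $G_{y,r+}$-fixed vectors are therefore spanned by
$\chi_{x,Y}$-eigenvectors with $Y\in\fg^*(k)_{y,-r}$. Such a vector is also a
$\chi_{y,Y}$-eigenvector, so $h_\sigma$ and $h_\tau$ agree on it. Thus $h\in A^r(G)$, and
Theorem \ref{thm:center} defines $\xi^r(\lambda)$. It acts by $\lambda([Y])$ on every
$\chi_{x,Y}$-eigenvector, which shows that $\xi^r$ is an injective algebra homomorphism.

A representation of depth $<r$ contains some $\chi_{y,0}$. Conversely, if $Y\sim0$, take $y$
close to $x$ as in Lemma \ref{lem:zero}. Then $G_{y,r}\subset G_{x,r}$, and $\chi_{x,Y}$ is
trivial on $G_{y,r}$. So an irreducible representation containing $\chi_{x,Y}$ has depth
$<r$.

Finally, let $G$ be split, $p>2$ and $r\in\Z_{(p)}$. The map of \cite{BC} depends on an
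element $\nu$ of valuation $r$. Its value at $\lambda$ acts on $\chi_{x,Y}$-eigenvectors by
$\lambda(\iota_x(Y))$, where $\iota_x(Y)\in\bar{\mathfrak t}^*/\!/W$ is the image of the
reduction of $\nu Y$ \cite[\S6.2]{BC}. We must show that $\iota_x(Y)$ depends only on
$[Y]$. Let $P\in\Z[\fg^*]^G$. Since $P$ is a sum of monomials of weight zero, $P(\nu Y)$ is
integral and its residue is unchanged by (E2). It is also unchanged by (E1). This residue is
the value of $P|_{\bar{\mathfrak t}^*}$ at $\iota_x(Y)$. The integral invariants separate
closed orbits in $\fg^*_\F$ \cite{Ses}, and these orbits correspond to the points of
$\bar{\mathfrak t}^*/\!/W$ \cite[Theorem 4]{KW}. The claim follows.
\end{proof}

The proof shows that the summand cut out by $\xi^r(1_{[Y_0]})$ is generated by the projective
objects $\cInd_{G_{x,r}}^{G(k)}\chi_{x,Y}$ with $Y\sim Y_0$.

\begin{lemma}\label{lem:levi}
Let $P=MN$ be a parabolic subgroup, and let $\pi\in R(M)_{\vartheta'}$ be irreducible. Then
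$e_\vartheta$ acts on $i_P^G\pi$ by a scalar that depends only on $\vartheta$ and
$\vartheta'$.
\end{lemma}
\begin{proof}
The center acts on $i_P^G\pi$ by scalars, and parabolic induction preserves depth
\cite[Theorem 5.2]{MP96}. This settles the case of depth zero. Otherwise, let $(x,Y)$ be a
type in $\pi$ of the same depth $r$ as $\pi$. View $\mathfrak m^*$ inside $\fg^*$ as the
annihilator of the two unipotent radicals. We have $P\cap G_{x,r}=M_{x,r}(N\cap G_{x,r})$, and
$\chi_{x,Y}$ is trivial on the second factor. So the functions in $i_P^G\pi$ supported on
$PG_{x,r}$ include a $\chi_{x,Y}$-eigenvector. The relations (E1) and (E2) for $M$ are
instances of those for $G$, so the class of $Y$ for $G$ depends only on $\vartheta'$.
\end{proof}

\section{Types over valued fields}\label{sec:fields}

Let $x,x'\in\B(G,L)$ be rational points, and let $Y\in\fg^*(L)_{x,-r}$ and
$Y'\in\fg^*(L)_{x',-r}$. Let $(\Omega,w)$ be a real-valued field extending $L$. We say that
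$h\in G(\Omega)$ \emph{links} the two pairs if there is $Z\in\fg^*(\Omega)$ with
\begin{equation}\label{eq:link}
\rv_x(Z-Y)>-r,\qquad\rv_{x'}(h^{-1}Z-Y')>-r.
\end{equation}

We are free to conjugate each pair by $G(L)$, changing $h$ accordingly. So assume that $x$
and $x'$ lie in the apartment of $T$. Let $P_x\subset G(\Omega)$ be generated by the
integral points of $T$ and the elements $u_\alpha(c)$ with $w(c)+\alpha(x)\ge0$. This group
preserves $\rv_x$. The Bruhat decomposition
\[
G(\Omega)=P_x\,N_G(T)(\Omega)\,P_{x'}
\]
holds for any real-valued field \cite[Th\'eor\`eme 7.3.4]{BT}. After conjugating $(x',Y')$
by $N_G(T)(L)$, we may thus write $h=gng'$ with $g\in P_x$, $n\in T(\Omega)$ and
$g'\in P_{x'}$. Put
\[
y=nx',\qquad a_i=\langle g^{-1}Y,X_i\rangle,\qquad a_i'=\langle ng'Y',X_i\rangle,\qquad
d_i=\min(\alpha_i(x),\alpha_i(y)).
\]
Then $w(a_i)\ge\alpha_i(x)-r$ and $w(a_i')\ge\alpha_i(y)-r$. Moreover, $h$ links the two
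pairs if and only if
\begin{equation}\label{eq:star}
w(a_i-a_i')>d_i-r\qquad\text{for all }i.
\end{equation}
Indeed, necessity is clear. For sufficiency, take the $i$-th coordinate of $g^{-1}Z$ to be
$a_i'$ if $d_i=\alpha_i(x)$, and $a_i$ otherwise.

\begin{lemma}\label{lem:family}
If $h$ does not link the two pairs, there is a series
$\eta(t)=1+\sum_{j\ge1}M_jt^j\in G(\Omega[[t]])$ with
\[
\rv_x(M_j)\ge jr,\qquad\rv_{x'}(h^{-1}M_jh)\ge jr,\qquad\langle Y-hY',M_1\rangle=1.
\]
It has the form $g\eta_i(ct)g^{-1}$ with $g\in G(\Omega)$ and $c\in\Omega$.
\end{lemma}
\begin{proof}
For some $i$ we have $w(a_i-a_i')=d_i-r$. Put $c=(a_i-a_i')^{-1}$. Then $c^jD_{ij}$ has
valuation at least $jr$ at both $x$ and $y$, so $g\eta_i(ct)g^{-1}$ has the required
properties.
\end{proof}

\begin{lemma}\label{lem:generic}
Suppose that $w(\Omega^\times)=\rv(L^\times)\oplus\Delta$, where $\Delta\subset\R$ is a
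$\Q$-subspace with $\Delta\cap\Q=0$. If some $h\in G(\Omega)$ links the two pairs, then
$Y\sim Y'$.
\end{lemma}
\begin{proof}
Let $\mathsf k$ be the residue field of $\Omega$. Let $\mathsf G_x$ be the reductive quotient
at $x$ over $L$, acting on $\mathsf V_x=\fg^*(L)_{x,-r}/\fg^*(L)_{x,-r+}$. A rational number
lies in $w(\Omega^\times)$ only if it lies in $\rv(L^\times)$. Hence the corresponding
quotient over $\Omega$ is $\mathsf V_x\otimes_\F\mathsf k$, and each generator of $P_x$ acts
on it through an element of $\mathsf G_x(\mathsf k)$. The same holds at $x'$.

Conjugating $(x',Y')$ by $T(L)$, we may assume that $w(\chi(n))\in\Delta$ for all
$\chi\in X^*(T)$. The characters with $w(\chi(n))=0$ form a direct summand of $X^*(T)$. By
moving an integral point of $T$ from $n$ into $g'$, we may assume that $\chi(n)=1$ for these
characters. Put $\lambda=y-x$. Since $x'-x$ is rational, $\alpha_i(\lambda)=0$ implies
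both $\alpha_i(x)=\alpha_i(x')$ and $\alpha_i(n)=1$.

Consider the images of $g^{-1}Y$ in $\mathsf V_x\otimes\mathsf k$ and of $g'Y'$ in
$\mathsf V_{x'}\otimes\mathsf k$. By \eqref{eq:star}, their $i$-th coordinates satisfy the
following conditions.
\begin{itemize}
\item If $\alpha_i(\lambda)>0$, the first one is zero.
\item If $\alpha_i(\lambda)<0$, the second one is zero.
\item If $\alpha_i(\lambda)=0$, they are equal.
\end{itemize}
With $\lambda$ fixed, these conditions define a closed subvariety of
$\mathsf G_x\times\mathsf G_{x'}$ over $\F$. It has a $\mathsf k$-point, and hence an
$\F$-point. Lifting that point to $G(L)_{x,0}\times G(L)_{x',0}$, we obtain conjugates
$Y_1\in\fg^*(L)_{x,-r}$ of $Y$ and $Y_1'\in\fg^*(L)_{x',-r}$ of $Y'$ that satisfy the three
conditions.

Let $Y_0$ be the part of $Y_1$ in the coordinates with $\alpha_i(\lambda)=0$. For small
$\delta>0$, the element $Y_0$ has valuation at least $-r$ at $x+\delta\lambda$ and at
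$x'-\delta\lambda$, while
\[
\rv_{x+\delta\lambda}(Y_1-Y_0)>-r,\qquad\rv_{x'-\delta\lambda}(Y_1'-Y_0)>-r.
\]
Therefore $Y\sim Y_1\sim Y_0\sim Y_1'\sim Y'$.
\end{proof}

\begin{proposition}\label{prop:nolink}
Let $C_1$ be a complete algebraically closed extension of $C$. Let $\Omega$ be the fraction
field of $(A_{C_1})_L$, with the valuation $w_{\rho_0}$. If $Y\not\sim Y'$, then no element
of $G(\Omega)$ links the two pairs.
\end{proposition}
\begin{proof}
Suppose that $h$ and $Z$ satisfy \eqref{eq:link}. Their entries are quotients of limits of
sequences of Witt series, so they involve only countably many elements of $C_1$. We may
therefore assume that the value group $\Delta_1$ of $C_1$ is countable. By (P2), the strict
inequalities \eqref{eq:link} remain true for $w_\rho$ when $\rho>\rho_0$ is close to
$\rho_0$. Choose such a $\rho$ with $1/\rho\notin\Delta_1$. The value group of $w_\rho$ on
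$\Omega$ is $\frac1e\Z\oplus\rho\Delta_1$, and $\rho\Delta_1\cap\Q=0$. Lemma
\ref{lem:generic} gives $Y\sim Y'$, a contradiction.
\end{proof}

\section{Hecke operators preserve geometric parameters}\label{sec:hecke}

Fix a type $(x,Y)$ for $G$ and a type $(x',Y')$ for $G_b$, of the same depth $r>0$ and with
$x,x'$ rational. We identify $G_b$ with $G$ over $\breve k$, so that its Frobenius is
$\varphi_b=\Ad(b)\circ\varphi$. Put $K=G_{x,r}$ and $K'=(G_b)_{x',r}$, with characters
$\chi$ and $\chi'$. Choose $0<\epsilon<\min(1,r/2)$ so small that $s=r-\epsilon$ satisfies
$K=G_{x,s}$ and $K'=(G_b)_{x',s}$.

\subsection{Lang torsors on the circle}

\begin{lemma}\label{lem:lang}
Let $S=\Spa(R,R^+)$ be strictly totally disconnected. Every $f\in B_R$ can be written as
$g-\varphi(g)$ with $g\in A_R$ and $w(g)\ge w(f)$.
\end{lemma}
\begin{proof}
The element $f$ is a convergent sum of monomials, each of valuation at least $w(f)$. So
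assume $f=[c]\varpi^n$. If $\rv_R(c)>0$, take $g=\sum_{j\ge0}\varphi^j(f)$.

Otherwise put $m=-\rv_R(c)\ge0$. The Witt vectors whose Teichm\"uller coefficients all have
valuation at least $-m$ form an additive group. Every equation $y-y^q=c'$ with
$\rv_R(c')\ge-m$ has a solution in $R$, and this solution satisfies $\rv_R(y)\ge-m/q$. Solving
successively modulo powers of $\varpi$, we find $g=\sum_{i\ge n}[y_i]\varpi^i$ with
$\rv_R(y_i)\ge-m/q$. For $\rho\le q\rho_0$ we then have
$w_\rho(g)\ge n-\rho_0m=w(f)$.
\end{proof}

\begin{proposition}\label{prop:lang}
The map $G(A)_{x,s}\to G(B)_{x,s}$, $\kappa\mapsto\kappa\varphi(\kappa)^{-1}$, is a
$K$-torsor of v-sheaves. The same holds for $x'$, $\varphi_b$ and $K'$.
\end{proposition}
\begin{proof}
By (P1), it suffices to prove surjectivity over a strictly totally disconnected $S$. Let
$u\in G(B_R)_{x,s}$. Apply Lemma \ref{lem:lang} to the coordinates of $\log u$ in a
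$k$-basis that diagonalizes $\rv_x$, and lift the result to the group. This gives
$\kappa_1\in G(A_R)_{x,s}$ with $\kappa_1^{-1}u\varphi(\kappa_1)\in G(B_R)_{x,2s}$. Repeat
with $2s,4s,\dots$. The product $\kappa=\kappa_1\kappa_2\cdots$ converges, and
$u=\kappa\varphi(\kappa)^{-1}$.
\end{proof}

Let $\bar A=\{w\ge-\epsilon\}/\{w>0\}$, a subquotient of the v-sheaf $A$, and define
$\bar B$ in the same way. Lemma \ref{lem:lang} and (P1) give an exact sequence
\[
0\longrightarrow\F_q\longrightarrow\bar A\xrightarrow{\,1-\varphi\,}\bar B\longrightarrow0.
\]
Together with $\psi$, it defines a rank one local system $\LL_\psi$ on $\bar B$, which
takes sums to tensor products.

Since $2s>r$, the formula $\beta(u)=\langle Y,\log u\rangle$ defines homomorphisms
$G(B)_{x,s}\to\bar B$ and $G(A)_{x,s}\to\bar A$. They commute with $\varphi$ and with
restriction, and $\chi=\psi\circ\beta$ on $K$. Hence the local system attached to $\chi$ and
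the torsor of Proposition \ref{prop:lang} is $\beta^*\LL_\psi$. Define $\beta'$ from
$(x',Y')$ in the same way.

\begin{lemma}\label{lem:AS}
If $n\ne0$ and $w([c]\varpi^n)\ge-\epsilon$, the pullback of $\LL_\psi$ along $[c]\varpi^n$
is trivial. Its pullback along $[t]:\BB\to\bar B$ is $\LL_{\rm AS}$.
\end{lemma}
\begin{proof}
Put $f=[c]\varpi^n$. If $n<0$, then $\rv_R(c)>0$ because $\epsilon<1$, and
$\sum_j\varphi^j(f)$ is a section of the torsor. If $n>0$, the proof of Lemma
\ref{lem:lang} gives local solutions of the form $\sum_{i\ge n}[y_i]\varpi^i$. Two of them
differ by a $\varphi$-invariant element of valuation at least $n$, so their images in
$\bar A$ glue to a section. Finally, if $y-y^q=t$, then $[y]-\varphi([y])$ equals $[t]$ in
$\bar B$.
\end{proof}

\subsection{A one-parameter family of regluings}

Write $R\langle t\rangle$ for the ring $R\langle t^{1/p^\infty}\rangle$ of functions on
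$S\times\BB$.

\begin{proposition}\label{prop:reglue}
Assume $Y\not\sim Y'$. Let $S=\Spa(R,R^+)$ be strictly totally disconnected, and let
$h\in G(A_R[1/\zeta])$. After replacing $S$ by the members of a finite clopen partition,
there is an element $\gamma\in G(B_{R\langle t\rangle})_{x,s}$ with
$h^{-1}\gamma h\in G(B_{R\langle t\rangle})_{x',s}$ such that the pullback of $\LL_\psi$ along
\[
\beta_h(\gamma):=\beta(\gamma)-\beta'(h^{-1}\gamma h)
\]
is the pullback of $\LL_{\rm AS}$ to $S\times\BB$.
\end{proposition}
\begin{proof}
By compactness, it suffices to work near the connected component of a rank one point $\fs$
of $S$. Let $C_\fs$ be the completed residue field at $\fs$. We first construct the family
over $L$, and then descend it.

\emph{Step 1: the family at $\fs$.} By Proposition \ref{prop:nolink} and Lemma
\ref{lem:family}, there is a series $\eta(t)=1+\sum M_jt^j$ over the fraction field of
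$(A_{C_\fs})_L$, with $M_j=c^jgD_{ij}g^{-1}$. Clearing the denominators of $c$ and of
$\Ad(g)$, we find a nonzero $d\in(A_{C_\fs})_L$ such that every $d^jM_j$ has entries in
$(A_{C_\fs})_L$.

Modulo terms of larger $w_{\rho_0}$-valuation, $d$ is a finite sum of monomials with
distinct exponents and equal valuations. Nonzero monomials are units. Dividing $d$ by one of
them and by $e$, we may assume that
\[
d\equiv e^{-1}\Bigl(1+\sum_{n\ne0}[c_n]\varpi^{n/e}\Bigr)
\]
modulo positive valuation, where the sum is finite and each term has valuation zero. The
series $\gamma_\fs=\eta(d[t])$ then converges in $G((B_{C_\fs\langle t\rangle})_L)$. By the
estimates of Lemma \ref{lem:family}, it lies in the depth-$r$ subgroup at $x$, and
$h^{-1}\gamma_\fs h$ lies in the depth-$r$ subgroup at $x'$. The terms with $j\ge2$ have depth
at least $2r$ in both cases. Therefore, modulo positive valuation,
\begin{equation}\label{eq:beta}
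\beta_h(\gamma_\fs)\equiv d[t]\equiv
e^{-1}\Bigl([t]+\sum_{n\ne0}[tc_n]\varpi^{n/e}\Bigr).
\end{equation}

\emph{Step 2: spreading out.} The map $R\to C_\fs$ has dense image. The valuation at $\fs$ of
an element of $R$ is the supremum of its spectral valuations on the clopen neighborhoods of
$\fs$. By the formula for $w$, both statements carry over to
$B_{R\langle t\rangle}\to B_{C_\fs\langle t\rangle}$. In particular, a strict lower bound on
a valuation at $\fs$ remains true on a clopen neighborhood.

Approximate the $c_n$ by elements of $R$, and the coordinates of $\gamma_\fs$ from Lemma
\ref{lem:coord} by elements of $(B_{R\langle t\rangle})_L$. Since $s<r$, after shrinking $S$
we obtain $\gamma_0\in G((B_{R\langle t\rangle})_L)_{x,s}$, whose value at $\fs$ is as close
to $\gamma_\fs$ as we wish. If it is close enough, then at $\fs$ the element
$h^{-1}\gamma_0h$ has depth at least $r$ at $x'$, and $\gamma_0$ satisfies \eqref{eq:beta}.
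Shrink $S$ again. Then $\gamma_0$ belongs to
\[
I=G((B_{R\langle t\rangle})_L)_{x,s}\cap h\,G((B_{R\langle t\rangle})_L)_{x',s}\,h^{-1},
\]
the monomials $[c_n]\varpi^{n/e}$ have valuation at least $-\epsilon$, and
$\beta_h(\gamma_0)$ is given by the right side of \eqref{eq:beta} over all of $S$.

\emph{Step 3: descent.} The group $I$ is $\Gamma$-stable. Let $I_j$ be defined like $I$, with
$2^{j-1}s$ in place of $s$. This filtration satisfies the hypotheses of Lemma
\ref{lem:avg}, and $\beta_h$ is a $\Gamma$-equivariant homomorphism on $I/I_2$. The product
of the $\Gamma$-conjugates of $\gamma_0$ is an invariant element of $I/I_2$, so it lifts to
some $\gamma\in I^\Gamma$. Taking the trace of \eqref{eq:beta} gives
\[
\beta_h(\gamma)=[t]+\sum_{n\ne0}[tc_{en}]\varpi^{n}.
\]
Now apply Lemma \ref{lem:AS}.
\end{proof}

\subsection{Vanishing of homology}

\begin{proposition}\label{prop:vanish}
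If $Y\not\sim Y'$, the $\chi'$-isotypic part of $i_b^*T_Vi_{1!}\cInd_K^{G(k)}\chi$ is zero.
\end{proposition}
\begin{proof}
Let $\HH$ be the v-sheaf $S\mapsto G(A_R[1/\zeta])$. By (P1), the sheaf of modifications
from $\mathcal E_b$ to $\mathcal E_1$ at the leg is
\[
\Sht=\{h\in\HH:hb=\varphi(h)\text{ in }G(B)\}.
\]
Put $\N=[\Sht/(K\times K')]$, and let $f:\N\to\Spa C$ be the structure map. The object
$i_{1!}\cInd_K^{G(k)}\chi$ is the $\natural$-pushforward of $\chi$ along
$[\Spa C/K]\to\Bun_G$. By base change and the projection formula, the $K'$-coinvariants of
$\chi'^{-1}\otimes i_b^*T_Vi_{1!}\cInd_K^{G(k)}\chi$ are $f_\natural\mathcal F$, where
\[
\mathcal F=\mathcal S_V\otimes(\chi\boxtimes\chi'^{-1}).
\]
We must show that $f_\natural\mathcal F=0$.

Define
\[
\M=\{(h,u,u')\in\HH\times G(B)_{x,s}\times G(B)_{x',s}:hu'b=u\varphi(h)\},
\]
and let $m:\M\to\HH$ be the first projection. By Proposition \ref{prop:lang}, we can write
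v-locally $u=\kappa\varphi(\kappa)^{-1}$ and $u'=\kappa'\varphi_b(\kappa')^{-1}$. Then
$\kappa^{-1}h\kappa'$ is a point of $\Sht$, well defined up to $K\times K'$. This defines a map
$\pi:\M\to\N$.

The elements $\kappa$ and $\kappa'$ are regular at the leg. So the map from $\M$ to the local
Hecke stack factors through $m$, and
\[
\pi^*\mathcal F\cong m^*\mathcal S\otimes\LL,\qquad
\LL=(\beta(u)-\beta'(u'))^*\LL_\psi,
\]
for a solid complex $\mathcal S$ on $\HH$. The locus $u=u'=1$ in $\M$ is $\Sht$, so the
$(K\times K')$-torsor $\Sht\to\N$ factors through $\pi$. By Lemma \ref{lem:solid}(a), the
identity of $f_\natural\mathcal F$ therefore factors through
$(f\pi)_\natural\pi^*\mathcal F$. By the projection formula, it now suffices to prove that
$m_\natural\LL=0$.

This can be checked after pullback to a v-cover of $\HH$. So let $h:S\to\HH$ and $\gamma$ be
as in Proposition \ref{prop:reglue}, and put $\M_S=\M\times_\HH S$. The formula
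\[
\theta(u,u')=(\gamma u,\ h^{-1}\gamma h\,u')
\]
preserves the equation $hu'b=u\varphi(h)$. It thus defines an automorphism $\theta$ of
$\M_S\times\BB$ over $S\times\BB$. Since $\beta$ and $\beta'$ are homomorphisms,
\[
\theta^*(\LL\boxtimes\Lambda)\cong\LL\boxtimes\LL_{\rm AS}.
\]
Hence $\LL\boxtimes\Lambda$ and $\LL\boxtimes\LL_{\rm AS}$ have isomorphic
$\natural$-pushforwards to $S$. By Lemma \ref{lem:solid}(b), base change and the projection
formula, the first pushforward is $(m_\natural\LL)|_S$ and the second is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Let $\vartheta'\ne\vartheta$ be an index for $G_b$ in \eqref{eq:dec}. Let $r>0$ be the larger
of the depths of $\vartheta$ and $\vartheta'$. If one of the two indices has depth less than
$r$, replace it by the class $[0]$ of depth $r$. By Theorem \ref{thm:xi}, this only enlarges
the corresponding summand. We now have two distinct classes of depth $r$.

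The representation $\pi$ has a resolution by direct sums of objects
$\cInd_{G_{x,r}}^{G(k)}\chi_{x,Y}$ with $Y$ in the first class, and $i_b^*T_Vi_{1!}$ commutes
with colimits. By Proposition \ref{prop:vanish}, the cohomology of $i_b^*T_Vi_{1!}\pi$
contains no type of the second class. So its $\vartheta'$-component is zero.
\end{proof}

\section{Stability}\label{sec:stable}

In this section $k$ has characteristic zero. A virtual character is a finite $\C$-linear
combination of irreducible characters. An elliptic element of $G(k)$ is always understood to
be strongly regular.

Let $g$ be elliptic, with centralizer $T_g$. The conjugacy classes in the stable class of $g$
form a torsor under the finite group
\[
\mathfrak D=\ker\bigl(H^1(k,T_g)\to H^1(k,G)\bigr)
=\ker\bigl(X_*(T_g)_{\Gal(\bar k/k)}\to\pi_1(G)_{\Gal(\bar k/k)}\bigr).
\]
The coroot lattice surjects onto $\mathfrak D$. For $\lambda$ in that lattice, write
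$g^\lambda$ for the corresponding translate of the class of $g$.

Take $V$ to be the adjoint representation of the dual group, and put
$\mathcal T=i_1^*T_Vi_{1*}$. The functor $\mathcal T$ induces an operator on virtual
characters, and for elliptic $g$ we have
\begin{equation}\label{eq:HKW}
(\mathcal T\Theta)(g)=\sum_{\lambda\in X_*(T_g)}\dim V[\lambda]\;\Theta(g^\lambda).
\end{equation}
This is \cite[Proposition 6.4.5 and Theorem 6.5.2]{HKW}, applied with $b=1$ to the
irreducible summands of $V$. Their highest weights lie in the coroot lattice, so no signs
occur.

\begin{proposition}\label{prop:ell}
If a virtual character $\Theta$ is constant on each elliptic stable class, then so is
$e_\vartheta\Theta$.
\end{proposition}
\begin{proof}
The weights of $V$ generate $\mathfrak D$. By \eqref{eq:HKW} and Fourier analysis on
$\mathfrak D$, a virtual character $\Theta$ is constant on elliptic stable classes if and
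only if $\mathcal T\Theta-(\dim V)\Theta$ vanishes on elliptic elements.

The functor $\mathcal T$ is right adjoint to $i_1^*T_{V^*}i_{1!}$. By Theorem
\ref{thm:hecke} it therefore preserves each factor of \eqref{eq:dec}, and so commutes with
$e_\vartheta$ on virtual characters.

It remains to see that $\ZZ(G)$ preserves the virtual characters that vanish on elliptic
elements. These are the virtual characters that kill all cuspidal functions, that is, all
functions whose non-elliptic strongly regular orbital integrals vanish. By Kazhdan's density
theorem \cite{Kaz}, a function is cuspidal exactly when it has trace zero on all properly
induced representations. This condition is preserved by $\ZZ(G)$.
\end{proof}

We use three results of Arthur \cite[\S6]{Art}; see \cite[\S3.2]{Var} for groups that are
not quasi-split. Elliptic virtual characters are meant in Arthur's sense. Their span has a
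basis in which each element is a combination of constituents of a single representation
induced from a discrete series, so this span is preserved by the Bernstein center.
\begin{itemize}
\item[(A1)] An elliptic virtual character is stable if it is constant on elliptic stable
classes.
\item[(A2)] The stable tempered virtual characters are the sums of virtual characters
$i_P^G\Theta_M$, where $\Theta_M$ is a stable elliptic virtual character of a Levi subgroup
$M$.
\item[(A3)] A function is unstable if and only if it is killed by every stable tempered
virtual character.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\Theta_M$ be a stable elliptic virtual character of a Levi subgroup $M$. By Lemma
\ref{lem:levi},
\[
e_\vartheta\,i_P^G\Theta_M=\sum_{\vartheta'}c_{\vartheta'}\,i_P^G(e_{\vartheta'}\Theta_M),
\]
where the $c_{\vartheta'}$ are scalars and $\vartheta'$ runs over finitely many indices for
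$M$. The group $M$ is tame. By Proposition \ref{prop:ell} for $M$ and by (A1), each
$e_{\vartheta'}\Theta_M$ is a stable elliptic virtual character. By (A2), $e_\vartheta$
therefore preserves stable tempered virtual characters.

If $f$ is unstable and $\Theta$ is a stable tempered virtual character, then
$\Theta(e_\vartheta*f)=(e_\vartheta\Theta)(f)=0$. By (A3), $e_\vartheta*f$ is unstable. So
$e_\vartheta$ is very stable.

Finally, $R(G)_{\le r}$ has only finitely many nonzero factors in \eqref{eq:dec}, because
$G(k)$ has finitely many orbits on $[\B_m]$ and each $\cInd_{G_{\sigma,r+}}^{G(k)}1$ is
finitely generated. Hence the depth-$r$ projector, and every element of the image of $\xi^r$,
is a finite linear combination of the $e_\vartheta$.
\end{proof}

\section{Remaining questions and comments}\label{sec:comments}

\paragraph{Depth zero.}
Theorem \ref{thm:stable} shows that $e_0$ is very stable. Our argument does not separate the
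Deligne--Lusztig parameters within depth zero, so it does not by itself prove the case $r=0$
of \cite[Conjecture 1.1]{BC}. That case follows whenever the inertial restriction of the
Fargues--Scholze parameter of a depth-zero representation determines its Deligne--Lusztig
parameter, which is the subject of \cite{CF,Fu2}. Under this hypothesis, each depth-zero
projector of \cite{BC} is the product of $e_0$ with an idempotent coming from the spectral
center. Such idempotents are very stable by \cite{Han}, so the product is very stable too.

\paragraph{The remaining hypotheses.}
Theorems \ref{thm:center}--\ref{thm:hecke} hold in any characteristic. Characteristic zero
enters only through the results quoted in Section \ref{sec:stable}. Tameness is used for the
Moy--Prasad isomorphism and for descent from $L$; we do not treat wildly ramified groups
beyond Theorem \ref{thm:center}.

\paragraph{Langlands parameters.}
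Chen, DeBacker and Tsai \cite{CDT} conjecture that the restricted parameter of a
representation of depth $r$ is the restriction of its Langlands parameter to $I_k^r$. We keep
the leg fixed throughout, so we obtain no information about the action of the Weil group, and
we do not prove this conjecture.

\end{document}
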